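\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[scale=0.68]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\Ord}{\mathcal O}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\mk}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Observability of Waves with a Time-dependent Potential:\\ Real Counterexamples and the Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
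We ask whether the geometric control condition makes the wave equation observable when its potential depends on time. This is known for potentials that are analytic in time. We show that it fails in every dimension $n\ge2$ for a smooth, real-valued, time-periodic potential, and we locate the threshold. If the $j$th time derivative of the potential is bounded by $M^{j+1}j!\,(\log(e+j))^{\gamma j}$ with $\gamma\le 3/2$, then a wave of at most exponential growth that vanishes in an open set for all times is zero, and the geometric control condition implies observability. Both statements are false for every $\gamma>3/2$.
\end{abstract}

\section{Introduction}

We study the wave equation with a bounded potential $c=c(t,x)$,
\begin{equation}\label{eq:wave}
  \Box u+cu=0\quad\text{in }\R\times\Omega,\qquad \Box=\partial_t^2-\Delta .
\end{equation}
Here $\Omega$ is a flat torus or a smooth bounded domain with Dirichlet boundary conditions, of dimension $n\ge 2$. Given an open set $\omega\subset\Omega$, the equation is \emph{observable} in time $T$ if all solutions satisfy
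\begin{equation}\label{eq:obs}
  \norm{(u(0),\partial_tu(0))}_{L^2\times H^{-1}}\le C\norm{u}_{L^2((0,T)\times\omega)} .
\end{equation}
By duality, this amounts to exact controllability by sources supported in $\omega$. For $c=0$ it follows from the \emph{geometric control condition}, which requires all rays of some fixed length to meet $\omega$, see~\cite{RT74,BLR92}. Whether this condition still suffices for smooth time-dependent potentials has, to our knowledge, remained open.

Our aim is to answer this question and to find out how much regularity in time is needed. We measure this regularity by the bounds
\begin{equation}\label{eq:class}
  \norm{\partial_t^jc}_{L^\infty(\R\times\Omega)}\le M^{j+1}\,j!\,\big(\log(e+j)\big)^{\gamma j},\qquad j=0,1,2,\dots
\end{equation}
For $\gamma\le3/2$ we prove unique continuation from $\R\times\omega$ for every non-empty open set $\omega$ (Theorem~\ref{thm:uc}). The geometric control condition then implies~\eqref{eq:obs} for some $T$ (Theorem~\ref{thm:obs}). For every $\gamma>3/2$ we construct a smooth real potential and a non-zero smooth wave that vanishes for all times on a set $\omega$ satisfying the geometric control condition (Theorem~\ref{thm:noobs} and Example~\ref{ex:gcc}). In this case~\eqref{eq:obs} fails for every $T$, and so does approximate controllability.

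Related to our construction is the work of Gerken and Lechleiter~\cite{GL17} on reconstructing a time-dependent potential from the wave it produces. They observe that an increment of the potential acts on the wave as a source, and that the error of this linearization is generated by the product of the increments of potential and wave. This error can be absorbed, which gives the tangential cone condition. A similar product arises for a wave that we prescribe ourselves, and we choose the increments such that the product is absorbed exactly. One linearization then yields the potential of our counterexamples. In the positive results, as in~\cite{GL17}, regularity of $c$ in time makes up for its roughness in space.

Two kinds of observability results are available for time-dependent potentials. Carleman estimates handle all bounded potentials, but need convexity conditions that are much stronger than geometric control, see, e.g.~\cite{Zha00,DZZ08}. Under the geometric control condition, a compactness argument reduces~\eqref{eq:obs} to unique continuation. The latter is provided by the theorem of Tataru, Robbiano--Zuily and H\"ormander~\cite{Tat95,RZ98,Hor97,Tat99} if $c$ is analytic in time, which is the case $\gamma=0$ of~\eqref{eq:class}. For this reason, results such as~\cite{JL14,Per23} work with potentials that are constant or analytic in time. Analyticity has been relaxed to a Gevrey condition for Schr\"odinger operators~\cite{FLL24}, and Holmgren's theorem extends to coefficients that are quasi-analytic in all variables~\cite{Fur20}. Our positive result needs no regularity in space and reaches beyond the quasi-analytic range $\gamma\le1$.

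On the negative side, Kumano-go~\cite{Kum63} constructed a wave supported outside a cylinder, for an equation with a first-order term. Alinhac and Baouendi~\cite{AB95} showed that a smooth potential alone can destroy local unique continuation, and H\"ormander~\cite{Hor00} obtained counterexamples of Gevrey class. These potentials are complex-valued. We know of no earlier example for $\Box+c$ with real $c$. Ours satisfy~\eqref{eq:class} and hence lie, with respect to time, in all Gevrey classes of order greater than one.

Several of our tools are borrowed. Gluing waves of increasing frequency is the classical method behind the counterexamples just cited, and the use of Bessel waves near their caustics goes back to~\cite{Joh60,Kum63}. Propagating the smallness of low time frequencies in successive steps is the strategy of Laurent and L\'eautaud~\cite{LL19}; we let the step length depend on the frequency. Convexified Carleman weights for the Helmholtz operator are standard, see, e.g.~\cite{Bur98}.

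We proceed as follows. Sections~\ref{sec:class} and~\ref{sec:uc} introduce the classes~\eqref{eq:class} and prove unique continuation. Section~\ref{sec:newton} computes a potential from an approximate wave, and Section~\ref{sec:counter} uses it to build the counterexample. Observability is the subject of Section~\ref{sec:obs}.

\emph{Notation:} We write $B_\rho$ for the open ball of radius $\rho$ about the origin, $r=|x|$, and $\hat v(\xi,x)$ for the unitary Fourier transform of $v$ in time. We set $\mk fg=\partial_tf\,\partial_tg-\nabla f\cdot\nabla g$, such that $\Box(fg)=f\Box g+2\mk fg+g\Box f$. Constants $C$ may change from line to line.

\section{Potentials that are almost analytic in time}\label{sec:class}

This section shows that the potentials~\eqref{eq:class} act boundedly on spaces with a suitable exponential weight in the time frequency.

\begin{definition}
For $\gamma\ge0$ and $M>0$, the set $\C_\gamma(M)$ consists of all real- or complex-valued $c\in L^\infty(\R\times\Omega)$ whose distributional time derivatives satisfy~\eqref{eq:class}. The union of these sets over $M$ is denoted by $\C_\gamma$.
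\end{definition}

The classes grow with $\gamma$, so it suffices to prove the positive results for $\gamma=3/2$. By the Denjoy--Carleman theorem, $\C_\gamma$ is quasi-analytic in time only for $\gamma\le1$. For $\epsilon>0$ and $\lambda\ge e^2$ we set
\begin{equation}\label{eq:weight}
  \sigma=\sigma(\lambda)=\epsilon(\log\lambda)^{-3/2},\qquad W(\xi)=\exp\big(-\sigma\min\{|\xi|,\lambda\}\big).
\end{equation}

\begin{lemma}\label{lem:mult}
For every $M>0$ there are $\epsilon>0$ and $C>0$ such that
\[
  \big\|W\,\widehat{bf}\big\|_{L^2(\R)}\le C\big\|W\hat f\big\|_{L^2(\R)}
\]
holds for all $\lambda\ge e^2$, all $f\in L^2(\R)$, and all $b=b(t)$ in $\C_{3/2}(M)$.
\end{lemma}

\begin{proof}
(1) Take a Littlewood--Paley decomposition $b=\sum_{k\ge1}b_k$. The spectrum of $b_k$ lies in $\{|\xi|\le2^k\}$, and for $k\ge2$ also in $\{|\xi|\ge2^{k-2}\}$. Iterating Bernstein's inequality gives, for $k\ge2$ and an absolute constant $C_0$,
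\[
  \norm{b_k}_\infty\le C_0(C_02^{-k})^j\|b^{(j)}\|_\infty\le C_0M\big(C_0M\,2^{-k}j\,(2k)^{3/2}\big)^j,\qquad 0\le j\le2^k .
\]
Choose $j=\lfloor\epsilon_12^kk^{-3/2}\rfloor$ with $\epsilon_1=\epsilon_1(M)\le1$ so small that the last bracket is at most $1/e$. Then $\norm{b_k}_\infty\le C\exp(-\epsilon_12^kk^{-3/2})$ for all $k\ge1$.

(2) Partition the frequency axis into intervals of length $2^k$. Multiplication by $b_k$ moves spectrum from one interval only into itself and its two neighbors. On these three intervals, $W$ varies by a factor of at most $\exp(3\sigma\min\{2^k,\lambda\})$. Thus multiplication by $b_k$ has norm at most
\[
  3\norm{b_k}_\infty\exp\big(3\sigma\min\{2^k,\lambda\}\big)
\]
in the weighted space. Further, $\sigma\min\{2^k,\lambda\}\le\epsilon\,2^k(k\log2)^{-3/2}$. This is clear if $2^k\le\lambda$, and otherwise follows since $\lambda(\log\lambda)^{-3/2}$ increases for $\lambda\ge e^2$. For small $\epsilon$, the operator norms are hence bounded by $C\exp(-\epsilon_12^kk^{-3/2}/2)$, and we can sum over $k$.
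\end{proof}

\section{Unique continuation up to the critical class}\label{sec:uc}

We next propagate the zeros of a wave from a ball to a larger ball. The following estimate says that, at time frequency $\xi$, crossing a shell of width $\delta$ only costs a factor $\exp(C|\xi|\delta^{3/2})$. This is the origin of the exponent $3/2$.

\begin{lemma}\label{lem:carleman}
Let $\rho\ge1$, $\tau\ge1$, $0<\delta\le1/1400$, and set
\[
  \phi(r)=\tau\Big(-4(r-\rho)+\frac{(r-\rho)^2}{2\delta}\Big).
\]
If $\xi\in\R$ satisfies $|\xi|\le\tau/(7\sqrt\delta)$ and $w\in H^2(\R^n)$ is supported in $\{\rho-\delta<r<\rho+3\delta\}$, then
\[
  \tau^{3/2}\norm{e^\phi w}_{L^2}+\tau^{1/2}\norm{e^\phi\partial_rw}_{L^2}\le C\norm{e^\phi(\Delta+\xi^2)w}_{L^2}
\]
with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
By orthogonality it suffices to treat $w=e^{-\phi}r^{-(n-1)/2}z(r)Y$ for a normalized spherical harmonic $Y$. Then $\norm{e^\phi(\Delta+\xi^2)w}_{L^2}=\norm{(S+A)z}$, where the norm on the right is that of $L^2(\mathrm dr)$,
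\[
  Sz=-z''+\Big(\frac\mu{r^2}-\phi'^2-\xi^2\Big)z,\qquad Az=2\phi'z'+\phi''z,
\]
and $\mu\in\R$ depends on $n$ and $Y$. On the support of $z$ we have $r\ge1/2$, $-5\tau\le\phi'\le-\tau$, and $\phi''=\tau/\delta$. Partial integration gives
\[
  2\operatorname{Re}(Sz,Az)=4\phi''\norm{z'}^2+\int\Big(4\phi'^2\phi''+\frac{4\mu\phi'}{r^3}\Big)|z|^2\dd r .
\]
The term containing $\mu$ is non-negative if $\mu\le0$. For $\mu>0$, its modulus is at most
\begin{align*}
  40\tau\int\frac\mu{r^2}|z|^2\dd r
  &\le40\tau\big(\norm{Sz}\norm z+(25\tau^2+\xi^2)\norm z^2\big)\\
  &\le\norm{Sz}^2+(1400\tau^3+40\tau\xi^2)\norm z^2\le\norm{Sz}^2+\frac{2\tau^3}\delta\norm z^2 .
\end{align*}
In both cases $\norm{(S+A)z}^2\ge2\tau^3\delta^{-1}\norm z^2+4\tau\delta^{-1}\norm{z'}^2$. As $\norm{e^\phi w}_{L^2}=\norm z$ and $\norm{e^\phi\partial_rw}_{L^2}\le\norm{z'}+C\tau\norm z$, the claim follows.
\end{proof}

Now let $v$ with $\norm v_{L^2(\R\times B_2)}\le1$ be a distributional solution of
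\begin{equation}\label{eq:v}
  \Box v+\partial_t(b_1v)+b_0v=0\quad\text{in }\R\times B_2,\qquad b_0,b_1\in\C_{3/2}(M).
\end{equation}
After a Fourier transform in time, this reads
\[
  (\Delta+\xi^2)\hat v=F,\qquad F=i\xi\,\widehat{b_1v}+\widehat{b_0v}.
\]
By interior elliptic regularity, $\hat v(\xi,\cdot)\in H^2_{\mathrm{loc}}(B_2)$ for almost every $\xi$, and the quantity
\[
  E(\lambda,\rho)=\Big(\int_{|\xi|\le\lambda}\int_{B_\rho}|\hat v|^2+|\partial_r\hat v|^2\dd x\dd\xi\Big)^{1/2}
\]
satisfies $E(\lambda,7/4)\le C\lambda^2$ for $\lambda\ge1$. We fix $\epsilon$ as in Lemma~\ref{lem:mult}, recall $\sigma$ from~\eqref{eq:weight}, and put
\[
  H(\lambda)=\lambda\,\sigma(\lambda),\qquad\delta(\lambda)=\Big(\frac{\sigma(\lambda)}{70}\Big)^{2/3}=\frac{(\epsilon/70)^{2/3}}{\log\lambda}.
\]

\begin{lemma}\label{lem:step}
There is $\lambda_*=\lambda_*(M,n)$ such that for all $\lambda\ge\lambda_*$ and $1\le\rho\le3/2$,
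\[
  E(\lambda,\rho)\le e^{-H(\lambda)}\quad\Longrightarrow\quad E\big(\lambda/20,\rho+\delta(\lambda)\big)\le e^{-H(\lambda/20)} .
\]
\end{lemma}

\begin{proof}
(1) Abbreviate $H=H(\lambda)$ and $\delta=\delta(\lambda)$, and set $\tau=H/(10\delta)$. Then $\tau/(7\sqrt\delta)=\lambda$, so that for large $\lambda$ Lemma~\ref{lem:carleman} applies to all $|\xi|\le\lambda$. Its weight decreases on $[\rho-\delta,\rho+3\delta]$ and satisfies
\[
  \phi(\rho-\delta)=0.45H,\qquad\phi(\rho+\delta)=-0.35H,\qquad\phi(\rho+2\delta)=-0.6H .
\]
Choose a smooth cut-off $\chi(r)$ with support in $(\rho-\delta,\rho+3\delta)$ that equals one on $[\rho,\rho+2\delta]$ and satisfies $0\le\chi\le1$ and $|\chi^{(j)}|\le C\delta^{-j}$ for $j=1,2$. Denote by $\norm\cdot_\lambda$ the norm of $L^2(\{|\xi|\le\lambda\}\times B_2)$ and set
\[
  X_0=\norm{e^\phi W\chi\hat v}_\lambda,\qquad X_1=\norm{e^\phi W\partial_r(\chi\hat v)}_\lambda .
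\]
Applying Lemma~\ref{lem:carleman} to $W(\xi)\chi\hat v(\xi,\cdot)$ and integrating in $\xi$ yields
\[
  \tau^{3/2}X_0+\tau^{1/2}X_1\le C\norm{e^\phi W\chi F}_\lambda+C\norm{e^\phi W[\Delta,\chi]\hat v}_\lambda .
\]

(2) We use Lemma~\ref{lem:mult} at almost every fixed $x$. Since $W=e^{-H}$ for $|\xi|\ge\lambda$,
\[
  \norm{e^\phi W\chi F}_\lambda\le C\lambda\norm{e^\phi W\chi\hat v}_{L^2(\R\times B_2)}\le C\lambda X_0+C\lambda e^{-0.55H}.
\]
The commutator involves only $\hat v$ and $\partial_r\hat v$, and is supported where $r\le\rho$ or $r\ge\rho+2\delta$. Hence
\[
  \norm{e^\phi W[\Delta,\chi]\hat v}_\lambda\le C\delta^{-2}\big(e^{0.45H}E(\lambda,\rho)+e^{-0.6H}E(\lambda,7/4)\big)\le C\lambda^3e^{-0.55H}.
\]
As $\tau=7\lambda\sqrt\delta$, we have $\tau^{3/2}/\lambda\to\infty$ for $\lambda\to\infty$. The term $C\lambda X_0$ can thus be absorbed, which leaves $X_0+X_1\le C\lambda^3e^{-0.55H}$.

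(3) For $\rho\le r\le\rho+\delta$ and $|\xi|\le\lambda/20$ we have $\chi=1$ and $e^\phi W\ge e^{-0.4H}$. Consequently,
\[
  E(\lambda/20,\rho+\delta)\le e^{-H}+C\lambda^3e^{-0.15H}\le e^{-0.1H}
\]
for large $\lambda$. It remains to note that $H(\lambda/20)/H(\lambda)\to1/20$.
\end{proof}

Each step gains a distance of order $1/\log\lambda$ and loses a fixed factor in the frequency. These distances are not summable, which proves our first main result.

\begin{theorem}\label{thm:uc}
Let $\Omega$ be a flat torus or any connected open subset of $\R^n$, and let $c\in\C_{3/2}$. Let $u$ be a distributional solution of $\Box u+cu=0$ in $\R\times\Omega$ such that, for some $a>0$, the function $e^{-a|t|}u$ belongs to $L^2(\R\times\mathcal K)$ for all compact $\mathcal K\subset\Omega$. If $u$ vanishes on $\R\times\omega$ for a non-empty open set $\omega$, then $u=0$.
\end{theorem}

\begin{proof}
(1) Suppose first that $\overline{B_2}\subset\Omega$ and that $u=0$ on $\R\times B_1$. The function $v=u/\cosh(at)$ belongs to $L^2(\R\times B_2)$, and we may assume that its norm is at most one. It solves~\eqref{eq:v} with
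\[
  b_1=2a\tanh(at),\qquad b_0=c+a^2-2a^2/\cosh^2(at).
\]
Both coefficients lie in $\C_{3/2}$, because the explicit terms are bounded and holomorphic in a strip.

Fix an integer $I$ with $20^I\ge\lambda_*$. Since $\delta(20^i)$ is a constant multiple of $1/i$, there is $J>I$ with $\sum_{i=I+1}^J\delta(20^i)\ge1/2$. We start from $E(20^J,1)=0$ and apply Lemma~\ref{lem:step} for $\lambda=20^J,\dots,20^{I+1}$, replacing the radius by $3/2$ whenever it exceeds this value. The result is $E(20^I,3/2)\le\exp(-H(20^I))$. Letting $I\to\infty$ shows that $u=0$ on $\R\times B_{3/2}$.

(2) Let $G\supset\omega$ be the largest open set with $u=0$ on $\R\times G$. If $G\ne\Omega$, then $G$ has a boundary point in $\Omega$. Choose $x_0\in G$ close to this point, and let $R$ be the distance from $x_0$ to the complement of $G$. Then the closed ball of radius $2R$ about $x_0$ is a Euclidean ball in $\Omega$. The assumptions are invariant under translations and dilations, so by (1) the ball of radius $3R/2$ lies in $G$. This contradicts the choice of $R$.
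\end{proof}

\section{Computing a potential from an approximate wave}\label{sec:newton}

Suppose that a real function $w$ almost solves the free wave equation. We look for a potential $c$ and a correction $z$ such that $u=w+z$ solves~\eqref{eq:wave}, that is,
\[
  \Box z+cw=-\Box w-cz .
\]
As in~\cite{GL17}, the left-hand side is the linearization, and the error $cz$ is the product of the two increments. If $z$ is a small pointwise multiple of $w$, then this error is a small multiple of the linear term $cw$. This pointwise analogue of the tangential cone condition allows us to absorb the error completely.

The remaining obstacle is the zero set of $w$, where the potential has no effect. In~\cite{GL17} such zeros are a source of ill-posedness, and a real oscillating wave cannot avoid them. On this set, the correction $z$ must cancel $\Box w$ by itself. A correction that is quadratic in $w$ does so wherever the zero set is non-characteristic.

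\begin{lemma}\label{lem:newton}
Let $w$ and $K$ be smooth real functions on an open subset of $\R^{1+n}$, and assume that
\[
  q=Kw^2-\mk ww
\]
has no zeros on $\supp\Box w$. Define the smooth function $g=\Box w/(2q)$, extended by zero outside $\supp\Box w$, and set
\begin{equation}\label{eq:newton}
  u=we^{gw},\qquad c=-2gKw-2\mk wg-\Box(gw)-\mk{gw}{gw}.
\end{equation}
Then $\Box u+cu=0$. Outside $\supp\Box w$ we have $u=w$ and $c=0$.
\end{lemma}

\begin{proof}
The product rule gives
\[
  e^{-gw}\Box u=\Box w+2g\mk ww+w\big(2\mk wg+\Box(gw)+\mk{gw}{gw}\big).
\]
Since $\Box w=2gq$, the first two terms add up to $2gKw^2$. The right-hand side therefore equals $-cw$.
\end{proof}

\section{Failure of unique continuation above the critical class}\label{sec:counter}

We fix $\gamma>3/2$ and first work in the plane, with polar coordinates $(r,\theta)$. For large integers $k$ we define
\[
  \delta_k=k^{-2\gamma/3},\qquad r_k=1+\sum_{i\ge k}\delta_i,\qquad\lambda_k=\lceil1.1^k\rceil,\qquad H_k=\lambda_k\delta_k^{3/2}=\lambda_kk^{-\gamma}.
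\]
The series converges precisely because $\gamma>3/2$, and $r_k$ decreases to $1$. We need the intervals
\begin{gather*}
  J_k=\big[r_k-\tfrac{\delta_k}{10},\,r_k+\tfrac{\delta_k}{10}\big],\qquad
  I_k=\big[r_{k+1}-\tfrac{\delta_{k+1}}{10},\,r_k+\tfrac{\delta_k}{10}\big],\\
  J_k^-=\big[r_k-\tfrac{\delta_k}{10},\,r_k-\tfrac{\delta_k}{20}\big],\qquad
  J_k^+=\big[r_k+\tfrac{\delta_k}{20},\,r_k+\tfrac{\delta_k}{10}\big].
\end{gather*}
Only consecutive intervals $I_k$ overlap, and $I_{k-1}\cap I_k=J_k$. Finally, we set
\[
  m_k=\big\lceil\lambda_k\big(r_k+\tfrac{\delta_k}5\big)\big\rceil,\qquad
  \kappa_k(r)=\Big(\frac{m_k^2}{r^2}-\lambda_k^2\Big)^{1/2},\qquad\psi_k=m_k\theta-\lambda_kt .
\]
The function $U_k=R_k(r)\cos\psi_k$ satisfies $\Box U_k=0$ if $R_k$ solves Bessel's equation
\begin{equation}\label{eq:bessel}
  R_k''+R_k'/r=\kappa_k^2R_k .
\end{equation}
The next lemma arranges that each of these waves ends where its neighbor is much larger.

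\begin{lemma}\label{lem:bessel}
For every sufficiently large $k_0$ there are positive solutions $R_k$ of~\eqref{eq:bessel} on $I_k$, $k\ge k_0$, with the following properties.
\begin{enumerate}
\item[(a)] On $I_k$ we have $\kappa_k\ge1$ and $|R_k^{(j)}|\le C_j\lambda_k^jR_k$, with $C_j$ independent of $k$ and $k_0$.
\item[(b)] For $k>k_0$ we have $R_k\le e^{-H_k/50}R_{k-1}$ on $J_k^+$ and $R_{k-1}\le e^{-H_k/50}R_k$ on $J_k^-$.
\item[(c)] For $k>k_0$ we have $R_k\le e^{-H_k/3}$ on $I_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $r_k\to1$ and $\lambda_k\delta_k\to\infty$, we have uniformly on $I_k$ that
\begin{equation}\label{eq:kappa}
  \kappa_k(r)^2=(2+o(1))\,\lambda_k^2\big(r_k+\tfrac{\delta_k}5-r\big)\qquad\text{as }k\to\infty .
\end{equation}
Thus $\kappa_k$ is comparable to $\lambda_k\sqrt{\delta_k}$. As $|\kappa_k'|=m_k^2/(r^3\kappa_k)$, it follows that $|\kappa_k'|+\kappa_k=o(\kappa_k^2)$. Let $h_k$ solve the Riccati equation
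\[
  h_k'=\kappa_k^2-h_k^2-h_k/r
\]
with $h_k=\kappa_k$ at the left end of $I_k$. For large $k$, the derivative of $h_k-1.05\kappa_k$ is negative wherever this function vanishes. Likewise, the derivative of $h_k-0.95\kappa_k$ is positive at its zeros. Hence $h_k$ exists on all of $I_k$ and
\begin{equation}\label{eq:h}
  0.95\,\kappa_k\le h_k\le1.05\,\kappa_k .
\end{equation}
We define $R_k$ by $R_k'=h_kR_k$ together with $R_{k_0}(r_{k_0})=1$ and $R_k(r_k)=R_{k-1}(r_k)$ for $k>k_0$. Then $R_k$ is positive, increasing, and solves~\eqref{eq:bessel}. Differentiating this equation proves (a).

(2) On $J_k$, the last factor in~\eqref{eq:kappa} is at most $0.3\delta_k$ for the index $k$, and at least $1.1\delta_k$ for the index $k-1$. Since $\lambda_k/\lambda_{k-1}\to1.1$, we obtain from~\eqref{eq:h} for large $k$ that
\[
  h_k\le0.82\,\lambda_k\sqrt{\delta_k},\qquad h_{k-1}\ge1.25\,\lambda_k\sqrt{\delta_k}\qquad\text{on }J_k .
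\]
So $\log(R_{k-1}/R_k)$ vanishes at $r_k$ and has derivative at least $0.4\lambda_k\sqrt{\delta_k}$ on $J_k$. This gives (b).

(3) On $[r_{k+1},r_k]$, the same formulas give $h_k\ge\lambda_k\sqrt{\delta_k}/2$, whence $R_{k+1}(r_{k+1})\le e^{-H_k/2}R_k(r_k)$. Since $H_{k-1}\ge0.9H_k$ for large $k$, we get $R_k(r_k)\le e^{-0.45H_k}$ for $k>k_0$. To the right of $r_k$, the function $R_k$ grows by a factor of at most $e^{0.082H_k}$, and (c) follows.
\end{proof}

We now glue these waves and apply Lemma~\ref{lem:newton} to the sum.

\begin{theorem}\label{thm:plane}
For every $\gamma>3/2$ there are real-valued $u,c\in C^\infty(\R\times\R^2)$, both $2\pi$-periodic in time, such that
\[
  \Box u+cu=0,\qquad c\in\C_\gamma,\qquad\supp u=\R\times\{|x|\ge1\}.
\]
Moreover, $c=0$ for $|x|\le1$, and $(u,c)=(1,0)$ for $|x|\ge2$.
\end{theorem}

\begin{proof}
(1) Take $k_0$ so large that $I_{k_0}\subset(1,3/2)$. Choose smooth cut-offs $0\le\chi_k\le1$, supported in the interior of $I_k$, with $\chi_k=1$ on $I_k\setminus(J_{k+1}^-\cup J_k^+)$ and $|\chi_k^{(j)}|\le C_j\delta_k^{-j}$. Let $\beta(r)$ be smooth and non-decreasing, with $\beta=0$ for $r\le r_{k_0}$, $\beta=2$ on $J_{k_0}^+$, and $\beta'>0$ wherever $\beta=1$. Extend $\beta R_{k_0}$ from $J_{k_0}$ to a smooth function $w_0(r)$ that is zero to the left of $J_{k_0}$, positive to its right, and equal to one for $r\ge2$. On $\{r>1\}$ we define
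\[
  w=w_0+\sum_{k\ge k_0}\chi_kU_k .
\]
Then $\Box w$ is supported in the disjoint closed annuli given by $r\in J_k^\pm$ for $k>k_0$, and by $r_{k_0}\le r\le2$. We specify the function $K=K(r)$ of Lemma~\ref{lem:newton} on each of them, and extend it smoothly in between.

(2) Consider the outer annulus $r_{k_0}\le r\le2$, and drop the index $k_0$. Here $w$ can vanish only where $\chi=1$ and $w=R(\cos\psi+\beta)$. At such a zero,
\[
  -\mk ww=R^2\big(\beta'^2+\kappa^2\sin^2\psi\big)>0,
\]
because $\sin\psi=0$ forces $\beta=1$. By periodicity and compactness, $q>0$ on the whole annulus if $K$ is a large constant. Since $w$ and $q$ are trigonometric polynomials in $t$, the potential~\eqref{eq:newton} extends on this annulus to a bounded holomorphic function of $t$ in a fixed strip. It thus satisfies~\eqref{eq:class} there.

(3) Next consider one of the annuli $r\in J_k^\pm$ with $k>k_0$. There $w=U+\tilde U$, where $U=R\cos\psi$ is the larger wave, namely $U_{k-1}$ on $J_k^+$ and $U_k$ on $J_k^-$. The term $\tilde U$ is the other wave times its cut-off. With $\kappa$ belonging to $U$, we choose $K=\kappa^2-(R'/R)^2$. As $-\mk UU=R'^2\cos^2\psi+\kappa^2R^2\sin^2\psi$, this choice removes all oscillations from the main part of $q$:
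\begin{equation}\label{eq:q0}
  KU^2-\mk UU=\kappa^2R^2\ge R^2 .
\end{equation}

We let $t$ vary in the complex strip $|\operatorname{Im}t|\le k^{-\gamma}/200$. There, the sines and cosines of $\psi_{k-1}$ and $\psi_k$ are bounded by $e^{H_k/200}$. Let us write $f\in\Ord(a,l)$ if $f$ is holomorphic in $t$ and all its derivatives in $(t,x)$ satisfy
\[
  |\partial^\alpha f|\le C_\alpha\lambda_k^{C_\alpha}e^{aH_k}R^l
\]
on the strip times the annulus, with $C_\alpha$ independent of $k$ and $k_0$. These classes are stable under differentiation, and the indices add under multiplication. By Lemma~\ref{lem:bessel}(a) and (b),
\[
  U\in\Ord\big(\tfrac1{200},1\big),\qquad\tilde U,\ \Box w=\Box\tilde U\in\Ord\big(-\tfrac3{200},1\big),\qquad K\in\Ord(0,0).
\]
Together with~\eqref{eq:q0}, this shows that $q-\kappa^2R^2\in\Ord(-\frac1{100},2)$. Note that $H_k/\log\lambda_k\to\infty$. For large $k_0$ we thus have $|q|\ge R^2/2$ in the whole strip, and $1/q\in\Ord(0,-2)$. Formula~\eqref{eq:newton} now gives
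\begin{equation}\label{eq:small}
  g\in\Ord\big(-\tfrac3{200},-1\big),\qquad gw\in\Ord\big(-\tfrac1{100},0\big),\qquad c\in\Ord\big(-\tfrac1{100},0\big).
\end{equation}

(4) By (2) and (3), Lemma~\ref{lem:newton} provides real, smooth, periodic functions $u$ and $c$ on $\{r>1\}$ with $\Box u+cu=0$. By~\eqref{eq:small} and Lemma~\ref{lem:bessel}(a) and (c), all derivatives of $u$ and $c$ tend to zero uniformly as $r\to1$. Both functions hence extend smoothly by zero to $\{r\le1\}$. For each $x$ with $|x|>1$, the function $w(\cdot,x)$ is a non-zero trigonometric polynomial. Since $u$ and $w$ have the same zeros, the support of $u$ is as claimed.

(5) It remains to prove~\eqref{eq:class} on the annuli $r\in J_k^\pm$. By~\eqref{eq:small}, $|c|\le Ce^{-H_k/200}\le C\exp(-1.05^k)$ in the strip. Cauchy's estimate gives for real $t$ that
\[
  |\partial_t^jc|\le C\,j!\,200^j\,k^{\gamma j}\exp(-1.05^k).
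\]
If $k\le50\log(e+j)$, this is of the form~\eqref{eq:class}. Otherwise $j<e^{k/50}$. Since $e^{1/50}<1.05$, we then have $\gamma j\log k\le1.05^k+C$, so that $k^{\gamma j}\exp(-1.05^k)$ is bounded.
\end{proof}

Rotating this example about an axis gives a compactly supported potential that shields a ball in any dimension. In particular, Theorem~\ref{thm:uc} is sharp for all $n\ge2$.

\begin{corollary}\label{cor:block}
For $n\ge2$ and $\gamma>3/2$ there are real-valued $u,c\in C^\infty(\R\times\R^n)$, both $2\pi$-periodic in time, with $\Box u+cu=0$ and $c\in\C_\gamma$, such that $u=0$ on $\R\times B_1$ and $(u,c)=(1,0)$ outside $\R\times B_9$.
\end{corollary}

\begin{proof}
Denote the functions of Theorem~\ref{thm:plane} by $u_*$ and $c_*$. Write $x=(x',x_n)$ and set $y(x)=(|x'|-3,x_n)\in\R^2$. Choose a smooth positive function $p$ on $\R^n$ that equals $|x'|^{-(n-2)/2}$ near $\{|y|\le2\}$ and equals one outside $B_6$. Define
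\[
  u(t,x)=p(x)\,u_*(t,y(x)),\qquad c(t,x)=c_*(t,y(x))+\Delta p(x)/p(x).
\]
Both functions are smooth, since $u_*(t,y(x))=1$ and $c_*(t,y(x))=0$ for $|x'|\le1$. Near $\{|y|\le2\}$, the Laplacian in cylindrical coordinates gives $\Delta(p\,f(y))=p\,\Delta_yf+f\Delta p$, so $\Box u+cu=0$ there. Elsewhere $u=p$ and the equation is obvious. Finally, $u$ vanishes where $|y|<1$, and this set contains the unit ball about $(3,0,\dots,0)$. We move this center to the origin.
\end{proof}

\section{Observability under the geometric control condition}\label{sec:obs}

From now on $\Omega$ is a flat torus, or a smooth bounded connected domain whose boundary has no contact of infinite order with its tangent lines. Rays are the generalized geodesics of~\cite{BLR92}. We use the following result from~\cite{RT74,BLR92}: if every ray of some fixed length meets the open set $\omega$, then~\eqref{eq:obs} holds for $c=0$ and some time $T_0$. For bounded $c$, solutions of~\eqref{eq:wave} with data in $L^2\times H^{-1}$ are defined by Duhamel's formula. By Gronwall's inequality they grow at most exponentially, at a rate depending only on $\Omega$ and $\norm c_\infty$.

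\begin{theorem}\label{thm:obs}
Assume that $\omega$ satisfies the geometric control condition. For every $M>0$ there are $T,C>0$ such that~\eqref{eq:obs} holds for all $c\in\C_{3/2}(M)$.
\end{theorem}

\begin{proof}
The set $\C_{3/2}(M)$ is invariant under time translations, and the norms of the state at two fixed times are uniformly equivalent. It hence suffices to prove~\eqref{eq:obs} with $(-T,T)$ in place of $(0,T)$. If this fails, there are $c_k\in\C_{3/2}(M)$ and corresponding solutions $u_k$ with initial data of norm one such that $\norm{u_k}_{L^2((-k,k)\times\omega)}\to0$.

Write $u_k=y_k+d_k$, where $y_k$ is the free wave with the same data. Since $\Box d_k=-c_ku_k$, the energy estimate bounds $d_k$ in $H^1((-T,T)\times\Omega)$ for every $T$. Along a subsequence, $d_k$ therefore converges in $L^2_{\mathrm{loc}}(\R,L^2(\Omega))$. Then $y_k=u_k-d_k$ converges in $L^2((0,T_0)\times\omega)$. By observability of the free equation, the initial data converge strongly to a limit of norm one. Consequently, $u_k\to u$ in $L^2_{\mathrm{loc}}(\R,L^2(\Omega))$.

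Along a further subsequence, $c_k\to c$ weak-$*$ in $L^\infty$, and the bounds~\eqref{eq:class} pass to the limit. Thus $u$ solves~\eqref{eq:wave} with $c\in\C_{3/2}(M)$, has non-zero initial data, and vanishes on $\R\times\omega$. This contradicts Theorem~\ref{thm:uc}.
\end{proof}

For the converse, we need many well-separated balls that nevertheless block all rays.

\begin{lemma}\label{lem:forest}
Let $\mathcal K\subset\Omega$ be compact and $\ell>0$. There are $\eta>0$ and finitely many points $x_i$ such that the closed balls $\overline{B(x_i,9\eta)}$ are disjoint Euclidean balls in $\Omega$, and every straight segment of length $\ell$ in $\mathcal K$ meets one of the balls $B(x_i,\eta)$.
\end{lemma}

\begin{proof}
On a torus we may assume that $\ell$ is less than the injectivity radius. For small $\eta$, choose at most $C\eta^{-2n}$ segments of length $\ell$ in $\mathcal K$ such that every other one has Hausdorff distance less than $\eta/2$ from one of them. On each chosen segment, mark at least $\ell/(40\eta)$ points with spacing $40\eta$.

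Consider a Poisson point process of intensity $\eta^{-n}$ in $\Omega$. Call a marked point $x$ good if $B(x,19\eta)$ contains exactly one point of the process, and this point lies in $B(x,\eta/2)$. This event has a probability $\pi_0>0$ that depends only on $n$. Along one segment these events are independent, since the balls are disjoint. The probability that some chosen segment has no good point is thus at most
\[
  C\eta^{-2n}(1-\pi_0)^{\ell/(40\eta)},
\]
which is less than one for small $\eta$. Fix an outcome in which every chosen segment has a good point, and let the $x_i$ be the points of the process attached to good points. Their mutual distances exceed $18\eta$, and they have the required properties.
\end{proof}

\begin{theorem}\label{thm:noobs}
Let $n\ge2$, $\gamma>3/2$, $\ell>0$, and let $\mathcal K\subset\Omega$ be compact. There are a finite union of balls $\omega\subset\Omega$ and real-valued, time-periodic $u,c\in C^\infty(\R\times\overline\Omega)$ with $c\in\C_\gamma$ such that
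\begin{enumerate}
\item[(a)] every straight segment of length $\ell$ in $\mathcal K$ meets $\omega$;
\item[(b)] $u$ is a non-zero solution of~\eqref{eq:wave} that vanishes on $\R\times\partial\Omega$ and on $\R\times\omega$.
\end{enumerate}
In particular, \eqref{eq:obs} fails for every $T$, and the equation is not approximately controllable from $\omega$ in any time.
\end{theorem}

\begin{proof}
Take $\eta$ and $x_i$ from Lemma~\ref{lem:forest} and put $\omega=\bigcup_iB(x_i,\eta)$. Let $p$ be smooth on $\overline\Omega$, positive in $\Omega$, and equal to one near all balls $\overline{B(x_i,9\eta)}$. If $\Omega$ has a boundary, we also require that $p$ coincides near $\partial\Omega$ with a positive first Dirichlet eigenfunction, so that $\Delta p/p$ is smooth on $\overline\Omega$. With the functions $u_*,c_*$ of Corollary~\ref{cor:block}, we set
\[
  u(t,x)=u_*\Big(\frac t\eta,\frac{x-x_i}\eta\Big),\qquad c(t,x)=\eta^{-2}c_*\Big(\frac t\eta,\frac{x-x_i}\eta\Big)\qquad\text{for }x\in B(x_i,9\eta),
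\]
and $u=p$, $c=\Delta p/p$ elsewhere. These definitions fit together smoothly and yield (a) and (b).

If $y$ solves $\Box y+cy=f$ with the same boundary conditions and $f$ vanishes outside $\R\times\omega$, then $\int_\Omega(u\,\partial_ty-y\,\partial_tu)\dd x$ is constant in time. All states reachable from zero at time $T$ hence lie in a fixed closed hyperplane.
\end{proof}

\begin{example}\label{ex:gcc}
The set $\omega$ in Theorem~\ref{thm:noobs} can be chosen to satisfy the geometric control condition in each of the following cases:
\begin{enumerate}
\item[(a)] $\Omega$ is a flat torus of dimension $n\ge2$, and here the geometric control time can be made arbitrarily small;
\item[(b)] $\Omega$ is a bounded domain and, for some $L$, no ray of length $L$ stays in $\partial\Omega$;
\item[(c)] $\Omega$ is a planar domain whose outer boundary curve is not convex.
\end{enumerate}
\end{example}

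\begin{proof}
For (a), take $\mathcal K=\Omega$ and $\ell$ small. For (b), recall that the rays of length $L$ form a compact set under uniform convergence~\cite[Section~24.3]{Hor85}. So there is $d>0$ such that each of them has a point at distance at least $2d$ from $\partial\Omega$. Every ray of length $L+d$ then contains a straight segment of length $d$ in $\mathcal K=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge d\}$, and we take $\ell=d$. In case (c), every boundary curve has a point at which $\Omega$ is strictly concave. A ray that stays in the boundary moves along it with unit speed and cannot pass such a point. Hence (b) applies.
\end{proof}

Theorems~\ref{thm:obs} and~\ref{thm:noobs} together show that the geometric control condition guarantees observability for all potentials in $\C_\gamma$ if and only if $\gamma\le3/2$. Two questions are not settled by our arguments. Theorem~\ref{thm:uc} uses the vanishing of the wave for all times, and we do not know for which $\gamma\in(0,3/2]$ a version that is local in time holds. Accordingly, the time in Theorem~\ref{thm:obs} depends on $M$, and we do not claim that it equals the geometric control time.

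\end{document}
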